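\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claims}{Claim}
\newtheorem{step}{Step}
\newtheorem{case}{Case}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\EE{\mathbb{E}}
\newcommand\M{\mathcal{M}}
\newcommand\A{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cY{\mathcal{Y}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
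\DeclareMathOperator{\Var}{Var}

\title{Subvarieties of the moduli space of curves\\ with level three structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-30pt}
\begin{abstract}
We prove that for $g \geq 53$ and $n \geq 3$, every subvariety of the moduli space of genus $g$
curves with a full level $n$ structure is of general type.  This was known for $n > 6g$, and it is
false for $n \leq 2$.  In particular, in these genera the Jacobian of a nonisotrivial curve over
$\C(t)$ never has all of its $3$-torsion rational.  The proof plays a Bogomolov--Miyaoka--Yau
inequality against the positivity of the height of the Gross--Schoen cycle.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\M_g$ be the moduli space of smooth complex projective curves of genus $g \geq 2$.  A
{\em full level $n$ structure} on such a curve is a symplectic basis for the $n$-torsion of its
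Jacobian.  Curves with a full level $n$ structure are parametrized by a finite cover $\M_g[n]$ of
$\M_g$, namely the quotient of Teichm\"{u}ller space by the group of mapping classes that act
trivially on mod $n$ homology.  For $n \geq 3$, the space $\M_g[n]$ is smooth and carries a universal
curve, and its subvarieties are all of log general type \cite{Zuo}.

A variety is of {\em general type} if its smooth projective models have big canonical bundles.  This
is much stronger than being of log general type.  For example, it excludes punctured rational and
elliptic curves.  We will study the following problem: for which $n$ is every subvariety of $\M_g[n]$
of general type?

\paragraph{Previous work.}
The known results come from the moduli space $\A_g[n]$ of principally polarized abelian varieties
with a full level $n$ structure, to which $\M_g[n]$ maps with finite fibers.  Nadel \cite{Nadel}
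proved that if $n$ is large compared to $g$, then entire curves in a compactification of $\A_g[n]$
lie in the boundary.  This was refined by Noguchi \cite{Noguchi}, Hwang--To \cite{HwangTo}, and
Rousseau \cite{Rousseau}, who showed that $n > 6g$ suffices.  For subvarieties of arbitrary dimension,
Abramovich--V\'{a}rilly-Alvarado \cite{AVA} proved that each subvariety of $\A_g$ becomes of general
type at a high enough level.  Brunebarbe \cite{Brunebarbe} proved that all subvarieties of $\A_g[n]$
are of general type for $n > 12g$, and Cadorel \cite{Cadorel} lowered this to $n > 6g$.  Cadorel also
showed that $n \geq 54$ suffices for the subvarieties not contained in a certain proper closed subset
of $\A_g[n]$.

In the other direction, the $2$-torsion on the Jacobian of $y^2 = (x-a_1) \cdots (x-a_{2g+2})$ is
defined over $\C(a_1,\ldots,a_{2g+2})$.  For $n \leq 2$, the space $\M_g[n]$ therefore contains a
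unirational subvariety of dimension $2g-1$.  This leaves the range $3 \leq n \leq 6g$.

\paragraph{Subvarieties.}
Our first theorem solves the problem for all $g \geq 53$.  Let $\kappa$ be the first
Miller--Morita--Mumford class.  It is an ample $\Q$-divisor class on the coarse moduli space
$\overline{\M}_g$ of stable curves \cite{CornalbaHarris}.  Set
\[c_g = \frac{g-52}{(2g-2)(19g-43)}.\]

\begin{maintheorem}[Subvarieties are of general type]
\label{maintheorem:generaltype}
For $g \geq 53$ and $n \geq 3$, every subvariety of $\M_g[n]$ is of general type.  More precisely, let
$X$ be a smooth projective variety of dimension $d \geq 1$ and let $\phi : X \rightarrow \overline{\M}_g$
be a morphism that is generically finite onto its image.  If $\phi$ lifts to $\M_g[n]$ over a dense
open subset of $X$, then
\[\vol(K_X) \geq c_g^d \cdot (\phi^{\ast} \kappa)^d > 0.\]
\end{maintheorem}

\begin{remark}
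Together with the Bombieri--Lang conjecture, Theorem \ref{maintheorem:generaltype} implies that for
each $g \geq 53$ there are only finitely many genus $g$ curves with a full level $3$ structure over any
given number field.  Compare \cite{AVA, Brunebarbe}.
\end{remark}

\paragraph{Function fields.}
Our second theorem spells out the case $d=1$.  It bounds the height of a curve over a function field
with no reference to its places of bad reduction.  For a family of stable curves $\cC \rightarrow B$
over a smooth projective curve, the degree of $\kappa$ on $B$ is the self-intersection
$\omega_{\cC/B}^2$ of the relative dualizing sheaf.

\begin{maintheorem}[Level structures over function fields]
\label{maintheorem:functionfields}
Fix $g \geq 53$ and $n \geq 3$.  Let $B$ be a smooth projective curve of genus $q$, and let
$\cC \rightarrow B$ be the stable model of a nonisotrivial smooth genus $g$ curve over $\C(B)$ with a
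full level $n$ structure.  Then $q \geq 2$ and $c_g \cdot \omega_{\cC/B}^2 \leq 2q-2$.
\end{maintheorem}

\begin{remark}
Both theorems need some hypothesis on $g$, since $\M_2[3]$ is birational to the Burkhardt quartic and
hence rational.  We do not expect $53$ to be the true threshold, and we make no claim for $g \leq 52$.
Our method is algebraic, and it does not address entire curves.
\end{remark}

\paragraph{Proof ideas for Theorem \ref{maintheorem:functionfields}.}
Near a node of a fiber, $\cC$ has an equation $xy = t^m$.  Let $\nu$ be the sum of $1/m$ over all the
nodes.  The orbifold Bogomolov--Miyaoka--Yau inequality gives
\begin{equation}
\label{eqn:introbmy}
\omega_{\cC/B}^2 \leq (2g-2)(2q-2) + 3 \nu.
\end{equation}
We must therefore show that $3\nu$ is less than a definite fraction of $\omega_{\cC/B}^2$.  If every
$m$ were divisible by $n$, this would follow from the slope inequality of \cite{CornalbaHarris}.  The
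obstacle is the Torelli group.  Separating twists and bounding pair maps act trivially on homology, so
nodes with $m=1$ occur at every level.

To pay for these nodes, we use an inequality of Zhang \cite{Zhang} that comes from the Gross--Schoen
cycle.  The monodromy of this cycle is essentially the Johnson homomorphism (see \cite{Hain}), so it
detects degenerations that the Jacobian misses.  Zhang's inequality bounds $\omega_{\cC/B}^2$ from
below by a sum of electrical invariants of the dual graphs of the fibers.  We rewrite these invariants
as sums over cuts, and then use a random spanning tree to reduce their estimation to the case of a
polygon.

\paragraph{Proof ideas for Theorem \ref{maintheorem:generaltype}.}
For a curve $B$ in a variety $X$, the genus of $B$ is usually far larger than $K_X \cdot B$.  We
prove that \eqref{eqn:introbmy} remains true with $K_X \cdot B$ in place of $2q-2$ whenever
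$\Omega_X|_B$ is nef.  Theorem \ref{maintheorem:functionfields} implies that $X$ is not uniruled, so
Miyaoka's generic semipositivity theorem provides many such curves.  We take them to be complete
intersections on a log canonical model of $X$.

\paragraph{Comments on the ingredients.}
Inequality \eqref{eqn:introbmy} follows from work of Miyaoka \cite{MiyaokaQuotient}; see Vojta
\cite{Vojta} and Tan \cite{Tan} for its use on fibered surfaces.  Lu--Zuo \cite{LuZuo} combined
inequalities of this kind with Moriwaki's slope inequality \cite{Moriwaki} in their work on Shimura
curves in the Torelli locus.  Our extension to higher-dimensional bases adapts Miyaoka's
Harder--Narasimhan argument \cite{MiyaokaChern}, using Higgs sheaves as in Simpson \cite{Simpson} and
Langer \cite{Langer}.  Our graph estimate strengthens one of Cinkir \cite{Cinkir}, which recovers
Moriwaki's inequality from Zhang's.  The excess over Cinkir's bound is the height jump of the Ceresa
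cycle, as was shown by de Jong--Shokrieh \cite{deJongShokrieh}.

\paragraph{Outline of paper.}
Section \ref{section:preliminaries} contains background on stable graphs, level structures, and
Zhang's inequality.  We rewrite the local terms of that inequality in \S \ref{section:formula} and
estimate them in \S \ref{section:estimate}.  The generalization of \eqref{eqn:introbmy} is in
\S \ref{section:bmy}, and the two main theorems are deduced in \S \ref{section:proofs}.

\paragraph{Notation and conventions.}
Varieties are irreducible and defined over $\C$.  Graphs are finite and may have loops and multiple
edges.  The valence of a vertex $v$ is $\val(v)$, with loops counted twice.

\section{Preliminaries}
\label{section:preliminaries}

We discuss stable graphs in \S \ref{section:graphs}, degenerations of curves with level structure in
\S \ref{section:level}, and Zhang's inequality in \S \ref{section:zhang}.

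\subsection{Basic facts about stable graphs}
\label{section:graphs}

A {\em stable graph} is a connected graph $\Gamma$ with an integer $h(v) \geq 0$ for each vertex and an
integer {\em length} $m_e \geq 1$ for each edge, such that
\[K(v) := 2h(v) - 2 + \val(v) > 0 \quad \text{for all vertices $v$.}\]
The {\em genus} of a connected subgraph is its first Betti number plus the sum of $h(v)$ over its
vertices.  The genus of $\Gamma$ will always be $g$.  When we contract edges, each new vertex is given
the genus of the subgraph that collapses to it.  For a set $S$ of edges, define
\[\ell(S) = \sum_{e \in S} m_e \quad \text{and} \quad \nu(S) = \sum_{e \in S} \frac{1}{m_e}.\]
We write $\ell(\Gamma)$ and $\nu(\Gamma)$ when $S$ consists of all the edges.

\paragraph{Bonds.}
A {\em bond} is a minimal set of edges whose deletion disconnects $\Gamma$.  Deleting it leaves two
components, its {\em sides}.  If a bond has $k$ edges and its sides $\Gamma_1$ and $\Gamma_2$ have
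genera $g_1$ and $g_2$, then
\begin{equation}
\label{eqn:sides}
g_1 + g_2 = g+1-k \quad \text{and} \quad \sum_{v \in \Gamma_i} K(v) = 2g_i + k - 2.
\end{equation}
In particular, $g_1,g_2 \geq 1$ if $k \leq 2$.  A {\em bridge} is an edge that forms a bond by itself.

\paragraph{Series classes.}
Each oriented edge determines a coordinate function $\HH_1(\Gamma;\Z) \rightarrow \Z$, which vanishes
exactly when the edge is a bridge.  Two edges that are not bridges are {\em in series} if their
coordinate functions agree up to sign.  Two distinct edges are in series if and only if they form a
bond.  The equivalence classes will be called {\em series classes}.  A bond with at least three edges
contains no bridge and contains at most one edge from each series class.

\begin{lemma}
\label{lemma:contract}
Let $\Gamma$ be a stable graph.
\begin{enumerate}
\item[(a)] Let $S$ be a series class.  Contracting all edges outside $S$ yields a polygon with $|S|$
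edges.  The genera of its vertices are positive and sum to $g-1$.
\item[(b)] Let $\{e_1,\ldots,e_k\}$ be a bond with $k \geq 3$, and let $S_i$ be the series class of
$e_i$.  Contracting all edges outside $S_1 \cup \cdots \cup S_k$ yields two vertices joined by $k$
internally disjoint paths, whose edge sets are $S_1,\ldots,S_k$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case the contracted graph $\Gamma'$ is connected and $\HH_1(\Gamma;\Z)$ surjects onto
$\HH_1(\Gamma';\Z)$.  In (a), it follows that $\HH_1(\Gamma';\Z)$ is generated by one cycle that uses
every edge, so $\Gamma'$ is a polygon.  If $|S| \geq 2$, then each of its vertices comes from a side of
a two-edge bond, so it has positive genus.  If $|S|=1$, then the only vertex has genus $g-1 \geq 1$.

In (b), orient the $e_i$ from one side of the bond to the other, orient each $S_i$ compatibly, and
regard $S_i$ as a $1$-chain.  Since both sides are connected, $\HH_1(\Gamma';\Z)$ consists of all
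$\sum t_i S_i$ with $\sum t_i = 0$.  The union of any three of the $S_i$ is thus a graph without bridges
that has first Betti number $2$ and contains three circuits.  Such a graph is a theta graph, and its
three branches are the three given $S_i$.  This proves (b).
\end{proof}

\subsection{Degenerations with level structure}
\label{section:level}

Let $X$ be a smooth variety and let $\cC \rightarrow X$ be a family of stable genus $g$ curves.  We
will say that this family is {\em good} if it is smooth outside a smooth divisor $D \subset X$, which
may be empty or disconnected.  Near a node of a fiber, a good family is \'{e}tale locally given by
$xy = t^m$, where $t$ is a local equation for $D$ and $m \geq 1$.  We make the dual graph of the fiber
over $b \in X$ into a stable graph $\Gamma_b$ by giving the corresponding edge the length $m$.

\begin{lemma}
\label{lemma:extend}
Fix $n \geq 3$.  Let $X$ be a smooth variety, and consider a family of smooth genus $g$ curves with a
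full level $n$ structure over a dense open subset of $X$.  It extends to a good family over an open
subset of $X$ whose complement has codimension at least $2$.
\end{lemma}
\begin{proof}
By Raynaud's criterion \cite[Expos\'{e} IX, 4.7]{SGA7}, the Jacobian has semistable reduction at each
point of codimension $1$.  The curve therefore has stable reduction there
\cite[Theorem 2.4]{DeligneMumford}.  Spread out these stable models and delete the singular locus of
the boundary divisor.
\end{proof}

The following restriction on edge lengths is well-known (see \cite{PikaartdeJong}).

\begin{lemma}
\label{lemma:level}
Let $\cC \rightarrow B$ be a good family over a curve, and assume that its generic fiber has a full
level $n$ structure.  Then $n$ divides $\ell(S)$ for every $b \in B$ and every series class $S$ of
$\Gamma_b$.
\end{lemma}
\begin{proof}
The monodromy around $b$ is the multitwist that twists $m_e$ times about the vanishing cycle of each
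edge $e$.  It acts trivially on mod $n$ homology, so the Picard--Lefschetz formula shows that
\[\sum_e m_e x_e y_e \equiv 0 \pmod{n} \quad \text{for all $x,y \in \HH_1(\Gamma_b;\Z)$.}\]
It is thus enough to find two cycles that traverse $S$ once and share no other edge.  By Lemma
\ref{lemma:contract}(a), each component of $\Gamma_b \setminus S$ is attached to $S$ at two vertices,
which may coincide.  No single edge of the component separates these vertices, since such an edge would
be in series with $S$.  By Menger's theorem, they are joined in the component by two edge-disjoint
paths.  Concatenating these paths with the edges of $S$ gives the two cycles.
\end{proof}

\subsection{Zhang's inequality}
\label{section:zhang}

View a stable graph $\Gamma$ as an electrical network in which each edge $e$ is a wire of length and
resistance $m_e$.  Let $r(x,y)$ be the effective resistance between points $x$ and $y$.  Define
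\[\tau(\Gamma) = \frac{1}{4} \int_{\Gamma} \left(\frac{d}{dx} r(x,p)\right)^2 dx
\quad \text{and} \quad \theta(\Gamma) = \sum_{v,v'} K(v) K(v') r(v,v').\]
The first expression does not depend on the point $p$ (see \cite{BakerRumely}), and the sum in the
second is over ordered pairs of vertices.  Set
\begin{equation}
\label{eqn:definez}
z(\Gamma) = \frac{36(g-1) \tau(\Gamma) + 3 \theta(\Gamma) - (g-1) \ell(\Gamma)}{4g+2}.
\end{equation}

\begin{theorem}[{Zhang \cite[\S\S 1.3--1.4]{Zhang}}]
\label{theorem:zhang}
Let $\cC \rightarrow B$ be a nonisotrivial good family over a smooth projective curve.  Then
$\omega_{\cC/B}^2 \geq \sum_{b \in B} z(\Gamma_b)$.
\end{theorem}

\begin{remark}
Zhang works with two graph invariants $\varepsilon$ and $\varphi$.  He proves that the height of the
canonical Gross--Schoen cycle is
\[\frac{2g+1}{2g-2} \Big(\omega_{\cC/B}^2 - \sum_b \varepsilon(\Gamma_b)\Big) - \sum_b \varphi(\Gamma_b),\]
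and in characteristic $0$ this is nonnegative by the Hodge index theorem.  Cinkir \cite[\S 4]{Cinkir}
showed that
\[\varepsilon = \frac{4g-4}{g} \tau + \frac{\theta}{2g} \quad \text{and} \quad
\varphi = \frac{5g-2}{g} \tau + \frac{\theta}{4g} - \frac{\ell}{4}.\]
These give $z = \varepsilon + \frac{2g-2}{2g+1} \varphi$, and hence the statement above.
\end{remark}

\section{The local term as a sum over bonds}
\label{section:formula}

In this section, we express $z(\Gamma)$ in terms of the bonds of a stable graph $\Gamma$.

\paragraph{Trees and forests.}
For a spanning subgraph $\Phi$ of $\Gamma$, let $w(\Phi)$ be the product of the lengths of the edges
not in $\Phi$.  Let $P(\Phi) = w(\Phi) / \sum_T w(T)$, where $T$ ranges over the spanning trees.  Thus
$P$ restricts to a probability distribution on spanning trees.  A {\em $2$-forest} is a spanning
forest with two components.  Kirchhoff's formula says that for vertices $v$ and $v'$,
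\begin{equation}
\label{eqn:kirchhoff}
r(v,v') = \sum_{\text{$2$-forests $\Phi$ separating $v$ from $v'$}} P(\Phi).
\end{equation}

\paragraph{Weights on bonds.}
The edges joining the two components of a $2$-forest $\Phi$ form a bond $\beta(\Phi)$.  For a bond
$\beta$, let $P(\beta)$ be the sum of $P(\Phi)$ over the $2$-forests with $\beta(\Phi) = \beta$.  If the
sides of $\beta$ have genera $g_1$ and $g_2$, set
\[\psi(\beta) = 4 g_1 g_2 + (|\beta|-2)(g_1+g_2).\]

\begin{proposition}
\label{proposition:formula}
We have $(2g+1) z(\Gamma) = (g-1) \ell(\Gamma) + 3 \sum_{\beta} P(\beta) \psi(\beta)$.
\end{proposition}

We will derive this from the next lemma.  It is a form of an identity of Richman--Shokrieh--Wu
\cite{RSW}, and we include a short proof.

\begin{lemma}
\label{lemma:tau}
We have $12 \tau(\Gamma) = \ell(\Gamma) - 2 \sum_{\beta} P(\beta) (|\beta|-2)$.
\end{lemma}
\begin{proof}
Fix a vertex $p$.  For a $2$-forest $\Phi$, let $R(\Phi)$ be its component not containing $p$.  Label
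the ends of each edge $e$ by $e^+$ and $e^-$.  Let $a_e$, $b_e$, and $j_e$ be the sums of $P(\Phi)$ over
the $2$-forests for which $R(\Phi)$ contains only $e^+$, only $e^-$, and both ends, respectively.  By
\eqref{eqn:kirchhoff},
\[r(e^+,p) = a_e + j_e, \quad r(e^-,p) = b_e + j_e, \quad r(e^+,e^-) = a_e + b_e.\]
As seen from the terminals $e^+$, $e^-$, and $p$, the network is therefore equivalent to a star whose
arms have resistances $a_e$, $b_e$, and $j_e$.

Along $e$, the function $r(x,p)$ is quadratic with leading coefficient $-(m_e - r(e^+,e^-))/m_e^2$
(see \cite{BakerRumely}), and its average slope is $(a_e-b_e)/m_e$.  Integrating gives
\begin{align*}
12 \tau(\Gamma) &= \sum_e \frac{(m_e-a_e-b_e)^2 + 3(a_e-b_e)^2}{m_e} \\
&= \ell(\Gamma) - 2 \sum_e (a_e+b_e) + 4 \sum_e \frac{a_e^2 - a_e b_e + b_e^2}{m_e}.
\end{align*}
We have $\sum_e (a_e+b_e) = \sum_{\beta} P(\beta) |\beta|$, so it remains to prove that the final sum
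equals $\sum_{\Phi} P(\Phi)$.  We do this by counting the vertices and the edges of the tree $R(\Phi)$.

Adding $e$ identifies the $2$-forests counted by $a_e$ with the spanning trees in which the path from
$e^+$ to $p$ begins with $e$.  Hence $a_e/m_e$ is the probability of this event, and similarly for
$b_e/m_e$.  At each vertex other than $p$ these probabilities sum to $1$.  It follows that
\[\sum_{\Phi} P(\Phi) \cdot \#\{\text{vertices of $R(\Phi)$}\} = \sum_v r(v,p)
= \sum_e \frac{a_e(a_e+j_e) + b_e(b_e+j_e)}{m_e}.\]

Now let $e$ be an edge that is not a loop.  The $2$-forests with $e \subset R(\Phi)$ correspond to the
$2$-forests of $\Gamma/e$ that separate $p$ from the contracted vertex.  By the star description, the
resistance between these two points of $\Gamma/e$ is $j_e + a_e b_e/(a_e+b_e)$.  The spanning trees of
$\Gamma/e$ are the spanning trees of $\Gamma$ containing $e$, which have total probability
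$(a_e+b_e)/m_e$.  Applying \eqref{eqn:kirchhoff} to $\Gamma/e$ and summing over $e$, we obtain
\[\sum_{\Phi} P(\Phi) \cdot \#\{\text{edges of $R(\Phi)$}\} = \sum_e \frac{(a_e+b_e) j_e + a_e b_e}{m_e}.\]
Loops contribute zero to both sides.  Subtracting this from the previous equation finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition:formula}]
By \eqref{eqn:kirchhoff} and \eqref{eqn:sides},
\begin{align*}
\theta(\Gamma) &= 2 \sum_{\beta} P(\beta) (2g_1 + |\beta| - 2)(2g_2 + |\beta| - 2) \\
&= 2 \sum_{\beta} P(\beta) \big(\psi(\beta) + (g-1)(|\beta|-2)\big).
\end{align*}
Lemma \ref{lemma:tau} then gives
$12(g-1) \tau(\Gamma) + \theta(\Gamma) = (g-1) \ell(\Gamma) + 2 \sum_{\beta} P(\beta) \psi(\beta)$.
Substitute this into \eqref{eqn:definez}.
\end{proof}

\section{Estimating the local term}
\label{section:estimate}

This section is devoted to the following estimate.

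\begin{proposition}
\label{proposition:estimate}
Let $\Gamma$ be a stable graph of genus $g \geq 7$ such that $\ell(S) \geq 3$ for every series class
$S$.  Then
\[(2g+1) z(\Gamma) \geq \frac{19g-43}{3} \, \nu(\Gamma).\]
\end{proposition}

\begin{remark}
Equality holds for a triangle with edges of length $1$ and vertices of genera $1$, $1$, and $g-3$.  This
graph is responsible for the number $53$ in our theorems.
\end{remark}

In \S \ref{section:separate} we separate the contributions of the different series classes, and in
\S \ref{section:polygon} we estimate each of them.

\subsection{Reduction to polygons}
\label{section:separate}

For a series class $S$, define
\[\sigma(S) = \sum_{\{e,e'\} \subset S} \frac{m_e m_{e'}}{\ell(S)} \, \psi(\{e,e'\}),\]
where the sum is over two-element subsets.  This is the value of $\sum_{\beta} P(\beta) \psi(\beta)$ on
the polygon from Lemma \ref{lemma:contract}(a).

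\begin{lemma}
\label{lemma:separate}
For every stable graph, $\sum_{|\beta| \geq 2} P(\beta) \psi(\beta) \geq \sum_S \sigma(S)$.
\end{lemma}
\begin{proof}
Let $T$ be a random spanning tree with distribution $P$.  For an edge $e$ of a bond $\beta$, adding $e$
to a $2$-forest shows that
\begin{equation}
\label{eqn:fundamentalcut}
P(\beta) = m_e \cdot \Pr\big(\text{$e \in T$ and $\beta(T-e) = \beta$}\big).
\end{equation}
The tree $T$ omits at most one edge from each series class $S$.  Let $f_S$ be the probability that it
omits one.  We will show that the bonds with two edges supply $f_S \, \sigma(S)$ and that the larger
bonds supply the rest.

\begin{claims}
\label{claim:two}
We have $\sum_{|\beta|=2} P(\beta) \psi(\beta) = \sum_S f_S \, \sigma(S)$.
\end{claims}
\begin{proof}[Proof of claim]
Let $e$ and $e'$ be distinct edges of $S$.  Exchanging $e$ and $e'$ identifies the spanning trees
omitting $e'$ with those omitting $e$, and it multiplies weights by $m_e/m_{e'}$.  Thus $T$ omits $e'$
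with probability $f_S m_{e'}/\ell(S)$.  This happens exactly when $e \in T$ and $\beta(T-e) = \{e,e'\}$,
so \eqref{eqn:fundamentalcut} gives $P(\{e,e'\}) = f_S m_e m_{e'}/\ell(S)$.
\end{proof}

Define the {\em type} of a bond with at least three edges to be the set
$\mathfrak{t} = \{S_1,\ldots,S_k\}$ of series classes that it meets.  By Lemma \ref{lemma:contract}(b),
the bonds of type $\mathfrak{t}$ are all the sets $\{e_1,\ldots,e_k\}$ with $e_i \in S_i$.  Let
$P(\mathfrak{t})$ be the sum of $P(\beta)$ over these bonds.

\begin{claims}
\label{claim:weights}
The following hold.
\begin{enumerate}
\item[(a)] If $\beta = \{e_1,\ldots,e_k\}$ has type $\mathfrak{t}$, then
$P(\beta) = P(\mathfrak{t}) \prod_i m_{e_i}/\ell(S_i)$.
\item[(b)] For each series class $S$, we have $\sum_{\mathfrak{t} \ni S} P(\mathfrak{t}) = (1-f_S) \ell(S)$.
\end{enumerate}
\end{claims}
\begin{proof}[Proof of claim]
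For $e \in S$, we have $e \in T$ and $|\beta(T-e)| \geq 3$ exactly when $S \subset T$.  Summing
\eqref{eqn:fundamentalcut} gives (b).  If $S \subset T$ and $e,e' \in S$, then $\beta(T-e')$ is obtained
from $\beta(T-e)$ by replacing $e$ with $e'$.  By \eqref{eqn:fundamentalcut}, making this replacement in
a bond $\beta$ multiplies $P(\beta)$ by $m_{e'}/m_e$.  This gives (a).
\end{proof}

Fix a type $\mathfrak{t} = \{S_1,\ldots,S_k\}$.  Choose the edges $e_i \in S_i$ independently, with
probabilities proportional to their lengths, and let $\EE_{\mathfrak{t}}[\psi]$ be the expected value
of $\psi(\{e_1,\ldots,e_k\})$.

\begin{claims}
\label{claim:expectation}
We have $\EE_{\mathfrak{t}}[\psi] \geq \sum_i \sigma(S_i)/\ell(S_i)$.
\end{claims}
\begin{proof}[Proof of claim]
Pass to the graph from Lemma \ref{lemma:contract}(b), and let $v$ be one of the two common endpoints of
its $k$ paths.  The genera of its vertices sum to $N = g+1-k$.  If $N=0$, then each $S_i$ is a single
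edge and both sides of the claim vanish.  Assume that $N > 0$.

Distribute $N$ tokens so that each vertex holds as many as its genus.  The bond $\{e_1,\ldots,e_k\}$
cuts the graph into two trees.  Let $x$ be the number of tokens on the side containing $v$, so $x$ is
the genus of that side.  Let $x_i$ be the number of these tokens that lie in the interior of the
$i^{\text{th}}$ path.  The $x_i$ are independent, and $x - \sum x_i$ is constant.  Writing
$\mu = \EE[x]$, we have
\begin{align*}
\EE_{\mathfrak{t}}[\psi] &= 4 \mu (N-\mu) + (k-2) N - 4 \sum_i \Var(x_i) \\
&\geq 4(g-1) \frac{\mu(N-\mu)}{N} - 4 \sum_i \Var(x_i).
\end{align*}
Here we used $4\mu(N-\mu) \leq N^2$ and $N + k - 2 = g-1$.

Let $x_i'$ be an independent copy of $x_i$.  If the two edges of $S_i$ that define $x_i$ and $x_i'$ are
distinct, then they form a bond whose sides have genera $|x_i - x_i'|$ and $g-1-|x_i-x_i'|$.  Therefore
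\[\frac{\sigma(S_i)}{\ell(S_i)} = 2 \, \EE\big[|x_i-x_i'| (g-1-|x_i-x_i'|)\big]
= 2(g-1) \, \EE|x_i - x_i'| - 4 \Var(x_i).\]
It is thus enough to show that $\sum_i \EE|x_i-x_i'| \leq 2\mu(N-\mu)/N$.

Let $p_s$ be the probability that the token $s$ lies on the side of $v$, so $\sum_s p_s = \mu$.  The
quantity $|x_i-x_i'|$ counts the tokens lying between the two chosen edges of $S_i$.  A token $s$ in the
interior of the $i^{\text{th}}$ path does so with probability $2p_s(1-p_s)$.  By concavity,
\[\sum_i \EE|x_i - x_i'| = \sum_s 2 p_s (1-p_s) \leq 2N \cdot \frac{\mu}{N} \Big(1 - \frac{\mu}{N}\Big),\]
as required.
\end{proof}

Claims \ref{claim:weights} and \ref{claim:expectation} give
\[\sum_{|\beta| \geq 3} P(\beta) \psi(\beta) = \sum_{\mathfrak{t}} P(\mathfrak{t}) \, \EE_{\mathfrak{t}}[\psi]
\geq \sum_S \frac{\sigma(S)}{\ell(S)} \sum_{\mathfrak{t} \ni S} P(\mathfrak{t}) = \sum_S (1-f_S) \sigma(S).\]
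Adding Claim \ref{claim:two} proves the lemma.
\end{proof}

\subsection{Bridges and polygons}
\label{section:polygon}

\begin{proof}[Proof of Proposition \ref{proposition:estimate}]
Set $\gamma = (19g-43)/3$.  If $e$ is a bridge whose sides have genera $i$ and $g-i$, then
$P(\{e\}) = m_e$ and $\psi(\{e\}) = 4i(g-i)-g \geq 3g-4$.  Proposition \ref{proposition:formula} and
Lemma \ref{lemma:separate} thus imply that
\[(2g+1) z(\Gamma) \geq \sum_{\text{bridges $e$}} (10g-13) m_e + \sum_S y(S),
\quad \text{where $y(S) = (g-1) \ell(S) + 3 \sigma(S)$.}\]
For a bridge $e$, we have $(10g-13) m_e \geq \gamma/m_e$.  It remains to prove that
$y(S) \geq \gamma \, \nu(S)$ for each series class $S$.

Write $k = |S|$ and $\ell = \ell(S)$.  Let $h_1,\ldots,h_k$ be the genera of the vertices of the polygon
from Lemma \ref{lemma:contract}(a).  They are positive and sum to $g-1$, so $k \leq g-1$.  Any two
vertices $i < j$ divide the polygon into arcs of positive integer lengths $\ell_{ij}$ and
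$\ell - \ell_{ij}$.  Expanding the definition of $\sigma(S)$ gives
\[\sigma(S) = 4 \sum_{i<j} h_i h_j \frac{\ell_{ij}(\ell - \ell_{ij})}{\ell}
\geq 4 \Big(1 - \frac{1}{\ell}\Big) \sum_{i<j} h_i h_j.\]
The last sum is smallest when all but one of the $h_i$ equal $1$, and it is then $(k-1)(2g-2-k)/2$.
We conclude that
\begin{equation}
\label{eqn:polygon}
y(S) \geq (g-1) \ell + 6 \Big(1 - \frac{1}{\ell}\Big)(k-1)(2g-2-k).
\end{equation}
Recall that $\ell \geq 3$.

\begin{case}
$k=1$.
\end{case}
Here $\nu(S) \leq 1/3$ and $y(S) \geq 3(g-1) \geq \gamma/3$.

\begin{case}
$k=2$.
\end{case}
Here $\nu(S) \leq 3/2$, and \eqref{eqn:polygon} gives $y(S) \geq 3(g-1) + 8(g-2) = 11g-19 \geq 3\gamma/2$.

\begin{case}
$3 \leq k \leq g-1$.
\end{case}
Here $\nu(S) \leq k \leq \ell$, and \eqref{eqn:polygon} gives
\[y(S) \geq k \big(g-1 + 6 u(k)\big), \quad \text{where $u(k) = (1-1/k)^2 (2g-2-k)$.}\]
The function $\log u$ is concave on $[3,g-1]$, so $u$ attains its minimum at an endpoint.  Since
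$g \geq 7$, we have $u(g-1) \geq g-3 \geq \frac{4}{9}(2g-5) = u(3)$.  Hence
$y(S) \geq k (g-1+6u(3)) = k \gamma$.
\end{proof}

\section{The canonical class inequality over a base of any dimension}
\label{section:bmy}

We now generalize \eqref{eqn:introbmy}.  No level structure is needed in this section.

\begin{proposition}
\label{proposition:bmy}
Let $\cC \rightarrow X$ be a good family of genus $g$ curves, smooth outside the smooth divisor $D$.  Let
$B \subset X$ be a smooth projective curve transverse to $D$.  Assume that the restricted family
$\cC_B \rightarrow B$ is nonisotrivial and that $\Omega_X|_B$ is nef.  Then
\[\omega_{\cC_B/B}^2 \leq (2g-2) \, K_X \cdot B + 3 \sum_{b \in B} \nu(\Gamma_b).\]
\end{proposition}

The proof uses four known results.
\begin{itemize}
\item The relative dualizing sheaf of a nonisotrivial, generically smooth family of stable curves over a
smooth projective curve is ample (Arakelov \cite{Arakelov}).
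\item A smooth proper Deligne--Mumford stack with generically trivial stabilizers and projective coarse
space has a finite flat cover by a smooth projective variety (Kresch--Vistoli \cite{KreschVistoli}).
\item If $Y$ is a smooth projective surface, then a line bundle with a nonzero map to $\Omega_Y$ is not
big (Bogomolov \cite{Bogomolov}).
\item If $G$ is a torsion-free Higgs sheaf of rank $r$ on a smooth projective surface that is slope
semistable for some ample class, then $c_1(G)^2 - 2c_2(G) \leq c_1(G)^2/r$ (Simpson \cite{Simpson}; see
also Langer \cite{Langer}).
\end{itemize}

\begin{proof}[Proof of Proposition \ref{proposition:bmy}]
Write $\omega = \omega_{\cC_B/B}$ and $\nu = \sum_b \nu(\Gamma_b)$ and $w = K_X \cdot B$.  Since
$\Omega_X|_B$ is nef, we have $w \geq 0$.

\begin{step}
We construct an orbifold vector bundle $V$ such that the proposition is equivalent to
$c_1(V)^2 \leq 3 c_2(V)$.
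\end{step}
Near a node with equation $xy = t^m$, the variety $\cC$ is the quotient of the smooth variety $uv = t$ by
the group of $m^{\text{th}}$ roots of unity, via $x = u^m$ and $y = v^m$.  These charts make $\cC$ the
coarse space of a smooth Deligne--Mumford stack $\widetilde{\cC}$.  Let $f : \cY \rightarrow B$ be the
restriction of $\widetilde{\cC}$ to $B$.  By transversality, $\cY$ is a smooth proper stack of dimension
$2$.  Its coarse space is $\cC_B$.  Since $dx/x = m \, du/u$, its relative dualizing sheaf is the pullback
of $\omega$.

Let $V$ be the restriction of $\Omega_{\widetilde{\cC}}$ to $\cY$, let $N$ be the normal bundle of $B$ in
$X$, and let $Z \subset \cY$ be the reduced substack of nodes.  There are exact sequences
\begin{gather}
0 \longrightarrow f^{\ast} (\Omega_X|_B) \longrightarrow V \longrightarrow I_Z \otimes \omega \longrightarrow 0,
\label{eqn:relative} \\
0 \longrightarrow f^{\ast} N^{\vee} \longrightarrow V \longrightarrow \Omega_{\cY} \longrightarrow 0.
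\label{eqn:conormal}
\end{gather}
A node with equation $xy=t^m$ contributes $1/m$ to the degree of $Z$, so $\deg Z = \nu$.  Letting $F$ be
the class of a fiber, \eqref{eqn:relative} gives $c_1(V) = \omega + wF$ and
\[c_1(V)^2 = \omega^2 + 2(2g-2) w, \qquad c_2(V) = (2g-2) w + \nu.\]
Thus $c_1(V)^2 \leq 3c_2(V)$ is the desired inequality.

\begin{step}
We pass to a Higgs bundle on a smooth surface and bound its Chern classes.
\end{step}
Choose a finite flat cover $Y \rightarrow \cY$ by a smooth projective surface, and pull everything back
to $Y$ without changing notation.  Both sequences remain exact, and all intersection numbers are
multiplied by the degree of the cover.  The class $H = c_1(V) = \omega + wF$ is ample on $Y$.

Let $\rho : V \rightarrow \Omega_Y$ be the composition of the surjection in \eqref{eqn:conormal} with
the injection $\Omega_{\cY} \rightarrow \Omega_Y$.  Its kernel is $f^{\ast} N^{\vee}$.  Make
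$E = V \oplus \cO_Y$ into a Higgs bundle by letting the Higgs field vanish on $\cO_Y$ and equal
$\rho : V \rightarrow \cO_Y \otimes \Omega_Y$ on $V$.  Let $G_1,\ldots,G_s$ be the successive quotients of
the Harder--Narasimhan filtration of this Higgs bundle with respect to $H$, with $G_1 \subset E$.  Let
$r_i$ be the rank of $G_i$, and define $\alpha_i$ by $c_1(G_i) \cdot H = r_i \alpha_i H^2$.  Then
\[\alpha_1 > \cdots > \alpha_s \quad \text{and} \quad \sum_i r_i \alpha_i = 1.\]
By \eqref{eqn:relative}, every quotient sheaf of $E$ is an iterated extension of quotients of the nef
bundle $f^{\ast}(\Omega_X|_B)$, of $I_Z \otimes \omega$, and of $\cO_Y$.  All such quotients have
nonnegative $H$-degree, so $\alpha_s \geq 0$.

The quantity $c_1^2 - 2c_2$ is additive in exact sequences.  Simpson's inequality and the Hodge index
theorem therefore give
\begin{equation}
\label{eqn:hn}
H^2 - 2c_2(V) \leq \sum_i \frac{c_1(G_i)^2}{r_i}
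\quad \text{and} \quad \frac{c_1(G_i)^2}{r_i} \leq r_i \alpha_i^2 H^2.
\end{equation}

\begin{step}
If $r_1 \leq 2$, then $c_1(G_1)^2 \leq 0$.
\end{step}
We have $c_1(G_1) \cdot H > 0$, so by Riemann--Roch it is enough to show that $c_1(G_1)$ is not big.
Suppose first that the Higgs field vanishes on $G_1$.  Then $G_1$ is a subsheaf of
$f^{\ast} N^{\vee} \oplus \cO_Y$, which is trivial on the fibers of $Y \rightarrow B$.  Hence
$c_1(G_1) \cdot F \leq 0$, and $c_1(G_1)$ is not big.

Otherwise, since $G_1$ is invariant under the Higgs field, it meets $\cO_Y$ nontrivially.  It is saturated
in $E$, so it contains $\cO_Y$.  As $r_1 \leq 2$, we get $G_1 = L \oplus \cO_Y$ for a line bundle
$L \subset V$ with $\rho|_L \neq 0$.  Bogomolov's theorem says that $c_1(G_1) = c_1(L)$ is not big.

\begin{step}
We have $c_1(V)^2 \leq 3c_2(V)$.
\end{step}
If $r_1 \geq 3$, then $\alpha_1 \leq 1/3$, and \eqref{eqn:hn} gives
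\[H^2 - 2c_2(V) \leq \sum_i r_i \alpha_i^2 H^2 \leq \alpha_1 H^2 \leq H^2/3.\]
If $r_1 \leq 2$, then \eqref{eqn:hn} and the previous step give
\[H^2 - 2c_2(V) \leq \sum_{i \geq 2} r_i \alpha_i^2 H^2 \leq \alpha_1 (1 - r_1 \alpha_1) H^2 \leq H^2/4.\]
In either case $H^2 \leq 3c_2(V)$.
\end{proof}

\section{Subvarieties of \texorpdfstring{$\M_g[n]$}{Mg[n]}}
\label{section:proofs}

Both main theorems come from the following consequence of \S \ref{section:estimate} and
\S \ref{section:bmy}.

\begin{corollary}
\label{corollary:main}
In the situation of Proposition \ref{proposition:bmy}, assume that $g \geq 53$ and that the generic fiber
of $\cC_B \rightarrow B$ has a full level $n$ structure for some $n \geq 3$.  Then
$c_g \cdot \omega_{\cC_B/B}^2 \leq K_X \cdot B$.
\end{corollary}
\begin{proof}
Write $\omega = \omega_{\cC_B/B}$.  By Lemma \ref{lemma:level}, Proposition \ref{proposition:estimate}
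applies to each $\Gamma_b$.  Together with Theorem \ref{theorem:zhang}, it gives
\[3 \sum_b \nu(\Gamma_b) \leq \frac{18g+9}{19g-43} \sum_b z(\Gamma_b) \leq \frac{18g+9}{19g-43} \, \omega^2.\]
Proposition \ref{proposition:bmy} now implies that
$\frac{g-52}{19g-43} \, \omega^2 \leq (2g-2) \, K_X \cdot B$.
\end{proof}

\subsection{Curves}

\begin{proof}[Proof of Theorem \ref{maintheorem:functionfields}]
The stable model exists by Lemma \ref{lemma:extend}.  If $q \geq 1$, then $\Omega_B$ is nef, and Corollary
\ref{corollary:main} with $X = B$ gives $c_g \cdot \omega_{\cC/B}^2 \leq 2q-2$.  The left side is positive,
so $q \geq 2$.  If $q=0$, then pulling back along a map from an elliptic curve onto $B$ would produce an
example with $q=1$, which we have just excluded.
\end{proof}

\subsection{Higher dimensions}

We will need Miyaoka's generic semipositivity theorem.

\begin{theorem}[{\cite[Corollary 8.6]{MiyaokaFoliation}}]
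\label{theorem:semipositive}
Let $X'$ be a normal projective variety of dimension $d \geq 2$ that is not uniruled, and let $H$ be an
ample $\Q$-divisor on $X'$.  For $m$ sufficiently large and divisible, let $B$ be the intersection of
$d-1$ general members of $|mH|$.  Then $\Omega_{X'}|_B$ is nef.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{maintheorem:generaltype}]
Every positive-dimensional subvariety of $\M_g[n]$ has a smooth projective model $X$ as in the statement,
so we need only prove the volume bound.  For $d=1$ this is Theorem \ref{maintheorem:functionfields}.
Assume that $d \geq 2$, and write $\kappa$ for $\phi^{\ast} \kappa$.  This class is semiample and big.

A rational curve through a general point of $X$ would carry a nonisotrivial family with a full level $n$
structure, contradicting Theorem \ref{maintheorem:functionfields}.  Hence $X$ is not uniruled, so $K_X$ is
pseudoeffective \cite{BDPP}.

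Fix a rational $\epsilon > 0$.  Since $\kappa$ is semiample, there is an effective $\Q$-divisor
$\Delta \sim_{\Q} \epsilon \kappa$ such that $(X,\Delta)$ is klt.  The divisor $K_X + \Delta$ is big, so
$(X,\Delta)$ has a log canonical model \cite[Corollary 1.1.1]{BCHM}.  This is a birational contraction
$X \dashrightarrow X'$ to a normal projective variety such that the pushforward $H$ of $K_X + \Delta$ is
ample and
\[H^d = \vol(K_X + \epsilon \kappa).\]
As the inverse map contracts no divisor, it identifies an open set $U \subset X'$ whose complement has
codimension at least $2$ with an open subset of $X$.  By Lemma \ref{lemma:extend}, after deleting a further
subset of codimension at least $2$ we can assume that the universal curve extends to a good family over
$U$.  Let $D \subset U$ be the associated smooth divisor.

Choose $m$ and $B$ as in Theorem \ref{theorem:semipositive}.  By Bertini's theorem, $B$ is a smooth
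projective curve that lies in $U$ and is transverse to $D$.  Both $\kappa$ and $H$ pull back to nef classes
on a common resolution of $X$ and $X'$, so the Khovanskii--Teissier inequality
\cite[Theorem 1.6.1]{Lazarsfeld} gives
\[\kappa \cdot B \geq m^{d-1} (\kappa^d)^{1/d} (H^d)^{(d-1)/d} > 0.\]
In particular, the family over $B$ is nonisotrivial, and Corollary \ref{corollary:main} applies to
$B \subset U$.  We deduce that
\[m^{d-1} H^d = (K_X + \epsilon \kappa) \cdot B \geq c_g \, \kappa \cdot B
\geq c_g \, m^{d-1} (\kappa^d)^{1/d} (H^d)^{(d-1)/d}.\]
Therefore $\vol(K_X + \epsilon \kappa) = H^d \geq c_g^d \, \kappa^d$.  Volume is continuous
\cite[Corollary 2.2.45]{Lazarsfeld}, so the theorem follows by letting $\epsilon$ tend to $0$.
\end{proof}

\end{document}
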